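\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\OO}{{\mathcal O}}

\begin{document}
\baselineskip=15.5pt

\title[Spaces of rational curves in compact complex manifolds]{On the spaces of rational
curves in compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every open semialgebraic subset of a complex projective scheme is shown to be an open and closed
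subspace, parametrizing smooth rational curves, of the Douady space of some simply connected compact
complex manifold. Its reduction is open and closed in the Barlet space. In particular, the components
of the space of curves in a compact complex manifold need not be pseudoconvex. It is also shown that
every open semialgebraic subset of a polydisc is the maximal set of extension in a Hartogs problem
with values in a compact complex manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{se1}

Let $X$ be a compact complex manifold, and consider a connected component of the space of compact
curves in $X$. Is this component pseudoconvex, in the sense that it carries a plurisubharmonic
exhaustion function? If $X$ is K\"ahler, the component is compact by the theorem of Fujiki and
Lieberman \cite{Fu}, \cite{Li}. In general it is not compact, and the question is whether some
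convexity takes the place of compactness.

Several results point in that direction. The area of a curve, measured with a Hermitian form
$\omega$, is always an exhaustion function. Verbitsky showed that the components are compact if
$dd^c\omega\,\leq\, 0$, and pseudoconvex if $dd^c\omega\,\geq\, 0$ \cite[Section 2]{Ve}. The second
case covers twistor spaces of hyperk\"ahler manifolds \cite{KV}. He also proved that the components
of the space of rational curves in the twistor space of a K3 surface are Stein. Cycle spaces of flag
domains provide further Stein examples \cite{Wo}. We recall the above question from Verbitsky's
lectures on \cite{Ve}, although we cannot point to a printed formulation of it.

A related question opens the paper \cite{Iv} of Ivashkovich. Let $\Delta$ be the unit disc and
$A_r\,=\,\{r\,<\,|\zeta|\,<\,1\}$. Suppose that a meromorphic map
$f\,:\,\Delta^n\times A_r\,\longrightarrow\, X$ extends to $U\times\Delta$, for some nonempty open
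subset $U\,\subset\,\Delta^n$. What is the maximal open subset $\widehat U\,\supset\, U$ such that $f$
extends meromorphically to $\widehat U\times\Delta$? For K\"ahler $X$ one has
$\widehat U\,=\,\Delta^n$, and the main theorem of \cite{Iv} implies that the complement of
$\widehat U$ is thin when $X$ has a pluriclosed metric. Examples in which extension fails badly for
other targets go back to Hirschowitz \cite{Hi} and Kato \cite{Ka}.

We answer the first question in the negative, and we show that in both questions every open
semialgebraic set occurs. Write ${\mathcal D}(X)$ for the Douady space of compact complex subspaces of
$X$ \cite{Do}, and ${\mathcal B}(X)$ for the Barlet space of compact one-dimensional cycles \cite{Ba}.
The following is proved in Sections \ref{se4} and \ref{se5}:
\begin{enumerate}
\item \textit{Let $Y$ be a complex projective scheme and $U\,\subset\, Y$ an open semialgebraic
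subset. There is a simply connected compact complex manifold $X$ such that $U$ is isomorphic to an open
and closed subspace of ${\mathcal D}(X)$, all of whose points are smooth rational curves. Moreover,
these curves form an open and closed subspace of ${\mathcal B}(X)$ isomorphic to $U_{\rm red}$.}
(See Theorem \ref{thm1}.)

\item \textit{A connected component of ${\mathcal D}(X)$, or of ${\mathcal B}(X)$, can be a spherical
shell in $\C^2$. Thus it need not be pseudoconvex, holomorphically convex, or Zariski open in a
compact complex space, even if it is smooth and consists of smooth rational curves.}
(See Corollary \ref{cor1}.)

\item \textit{For every open semialgebraic subset $U\,\subset\,\Delta^n$, there is a holomorphic map
from $\Delta^n\times A_r$ to a simply connected compact complex manifold for which
$\widehat U\,=\,U$.} (See Theorem \ref{thm2}.)
\end{enumerate}

The first statement may be compared with Vakil's Murphy's law \cite{Va}, which realizes all
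singularity types defined over $\mathbb Z$ on Hilbert schemes. Here an entire component is prescribed
up to biholomorphism, and it is allowed to have a real boundary.

In Section \ref{se2} the set $U$ is described by the positivity of a single Hermitian form along a
projective line. This rests on the elimination of inequalities due to Motzkin \cite{Mo} and Pecker
\cite{Pe}. In Section \ref{se3} positivity is turned into the condition that a certain rational curve
in a flag manifold lie in a flag domain $D$. This domain has a compact quotient $M$, of the kind studied
by Griffiths and Schmid \cite{GS}. The flat bundle defining the locally homogeneous structure of $M$ is
trivial on any rational curve. Hence rational curves in $M$ lift to $D$, and the compact manifold $M$
still detects the inequality. In Section \ref{se4} all unwanted deformations of the curves are removed by
blowing up; the use of blow-ups to impose incidence conditions is familiar from \cite{Va}.

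The manifolds that we obtain have large dimension. We do not decide the first question for threefolds,
in particular for twistor spaces of four-manifolds; see Question \ref{q1}.

\section{Semialgebraic sets and Hermitian forms}\label{se2}

Complex spaces are allowed to be nonreduced, and an open subset of a complex space carries the induced
structure. Manifolds are connected.

We identify $\PP^n$ with a compact real algebraic subset of the real vector space of Hermitian matrices
by
\begin{equation}\label{e1}
(y_0:\cdots:y_n)\,\longmapsto\,\big(y_i\overline{y_j}/|y|^2\big)_{i,j}\, .
\end{equation}
A subset of $\PP^n$ is \textit{semialgebraic} if its image is semialgebraic. Equivalently, in each standard affine
chart it is a finite Boolean combination of sets defined by real polynomial inequalities.

\subsection{Elimination of inequalities}

The next lemma is due to Pecker \cite{Pe}. Its proof is short, so we include it.

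\begin{lemma}\label{lem1}
For every $k\,\geq\,1$ there is a real polynomial $R_k(x_1,\,\cdots,\,x_k;\,u)$, monic of degree
$2^{k-1}$ in $u$, such that the following hold for all $x\,\in\,\R^k$:
\begin{enumerate}
\item If all $x_i\,\geq\,0$, then all complex roots of $R_k(x;\,\cdot)$ lie in the interval
$[0,\,2\sum_i x_i]$.

\item If $R_k(x;\,\cdot)$ has a real root $u\,\geq\,0$, then all $x_i\,\geq\,0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R_1\,=\,u-x_1$. Given $R_k$, put
$$
s\,=\,x_1+\cdots+x_{k+1}\, ,\qquad a_i\,=\,x_{i+1}(x_1+\cdots+x_i)\quad (1\,\leq\, i\,\leq\, k)\, ,
$$
and define $R_{k+1}(x;\,u)\,=\,R_k(a;\,(u-s)^2)$. Observe that
\begin{equation}\label{e2}
2\sum_i a_i\,=\,s^2-\sum_i x_i^2\, .
\end{equation}

If all $x_i\,\geq\,0$, then all $a_i\,\geq\,0$. By \eqref{e2}, every root $v$ of $R_k(a;\,\cdot)$ lies
in $[0,\,s^2]$. So the roots $s\pm\sqrt{v}$ of $R_{k+1}(x;\,\cdot)$ lie in $[0,\,2s]$.

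Now let $u\,\geq\,0$ be a root of $R_{k+1}(x;\,\cdot)$. Then $v\,=\,(u-s)^2$ is a nonnegative root of
$R_k(a;\,\cdot)$, so all $a_i\,\geq\,0$. By induction on $i$, the nonzero numbers among
$x_1,\,\cdots,\,x_i$ have the same sign. Thus either all $x_i\,\geq\,0$, or all $x_i\,\leq\,0$. In the second case
$s\,\leq\,0\,\leq\,u$, which gives $v\,\geq\,s^2$. On the other hand, statement (1) for $R_k$ and
\eqref{e2} give $v\,\leq\,s^2-\sum_i x_i^2$. Therefore $x\,=\,0$.
\end{proof}

\subsection{The Hermitian form attached to a closed set}

Let $(z_0:z_1)$ be homogeneous coordinates on $\PP^1$, and set $\zeta\,=\,z_1/z_0$. Suppose that $v_+$
and $v_-$ are $p$--tuples of complex polynomials in $(y,\,z)$, all bihomogeneous of the same bidegree.
Then the sign of
\begin{equation}\label{e3}
h\,=\,|v_+|^2-|v_-|^2
\end{equation}
is a well defined function on $\PP^n\times\PP^1$.

\begin{proposition}\label{prop1}
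Let $K\,\subset\,\PP^n$ be a closed semialgebraic subset. There are an integer $p\,\geq\,2$, tuples
$v_+$ and $v_-$ as above, and a number $\rho\,>\,0$, such that
\begin{enumerate}
\item $v_+$ has no zero on $\PP^n\times\PP^1$,

\item $h(y,\,\zeta)\,>\,0$ for all $y\,\in\,\PP^n$ and $\rho\,\leq\,|\zeta|\,\leq\,\infty$, and

\item $h$ is positive at every point of $\{y\}\times\PP^1$ if and only if $y\,\notin\,K$.
\end{enumerate}
\end{proposition}

\begin{proof}
A closed semialgebraic subset of a real vector space is a finite union of sets, each defined by
finitely many nonstrict polynomial inequalities \cite[Theorem 2.7.2]{BCR}. So
$$
K\,=\,\bigcup_{\alpha=1}^{\ell}\,\{g_{\alpha,1}\,\geq\,0,\,\cdots,\,g_{\alpha,k_\alpha}\,\geq\,0\}\, ,
$$
where $\ell,\,k_\alpha\,\geq\,1$, and the $g_{\alpha,i}$ are real polynomial functions of the matrix in
\eqref{e1}. Define
$$
h_0(y,\,\zeta)\,=\,\prod_{\alpha=1}^{\ell}
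R_{k_\alpha}\big(g_{\alpha,1}(y),\,\cdots,\,g_{\alpha,k_\alpha}(y);\,|\zeta|^2\big)^2\, .
$$
This function is nonnegative, and it is a monic polynomial in $|\zeta|^2$ of some degree $d\,\geq\,2$.
By Lemma \ref{lem1}, the function $h_0(y,\,\cdot)$ has a zero in $\C$ if and only if $y\,\in\,K$.

For a large integer $c$, the function $h\,=\,|y|^{2c}\,|z_0|^{2d}\,h_0$ is a polynomial. It is homogeneous
of degree $c$ in each of $y$ and $\overline y$, and of degree $d$ in each of $z$ and $\overline z$. Being
real valued, it can be written as
$$
h\,=\,\overline{\mu}^{\,t}\,Q\,\mu\, ,
$$
where $\mu$ is the column vector of all monomials in $(y,\,z)$ of bidegree $(c,\,d)$, and $Q$ is a
Hermitian matrix. Let $p$ be the number of these monomials. Choose $\kappa\,>\,0$ such that
$\kappa^2I-Q$ is positive definite, and put
$$
v_+\,=\,\kappa\,\mu\, ,\qquad v_-\,=\,(\kappa^2I-Q)^{1/2}\mu\, .
$$
Then \eqref{e3} and statement (1) hold. For $z_0\,=\,0$ we have $h\,=\,|y|^{2c}|z_1|^{2d}\,>\,0$. This gives
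(2), since $\PP^n$ is compact. Together with the description of the zeros of $h_0$, it also gives (3).
\end{proof}

\section{A flag domain and its compact quotients}\label{se3}

Throughout this section we fix $K\,\subset\,\PP^n$, and the data $p$, $v_\pm$, $h$, $\rho$ given by
Proposition \ref{prop1}.

\subsection{The flag domain}

Equip $\C^p\oplus\C^p$ with the Hermitian form $|x_+|^2-|x_-|^2$, and let $G\,=\,{\rm SU}(p,p)$ be its
special unitary group. Let $\FF$ be the projective manifold of flags
$$
L\,\subset\,H\,\subset\,\C^p\oplus\C^p\, ,\qquad \dim L\,=\,1\, ,\quad \dim H\,=\,p+1\, .
$$

\begin{definition}
Let $D\,\subset\,\FF$ be the open subset consisting of the flags for which the Hermitian form is
positive on $L$ and has signature $(1,\,p)$ on $H$.
\end{definition}

\begin{lemma}\label{lem2}
The group $G$ acts transitively on $D$, with compact stabilizers. The manifold $D$ is simply connected.
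\end{lemma}

\begin{proof}
A point of $D$ amounts to an orthogonal decomposition
$$
\C^p\oplus\C^p\,=\,L\oplus(L^\perp\cap H)\oplus H^\perp
$$
into subspaces of signatures $(1,\,0)$, $(0,\,p)$ and $(p-1,\,0)$. Choosing orthonormal bases of the
summands shows that ${\rm U}(p,p)$ is transitive. As scalars act trivially, $G$ is transitive too. The
stabilizers are compact because the summands are definite.

The $G$--equivariant map $(L,\,H)\,\longmapsto\,L^\perp\cap H$ makes $D$ a differentiable fiber bundle,
with fiber $\PP^{p-1}$, over the space of negative definite subspaces of dimension $p$. These subspaces are
the graphs of the $p\times p$ matrices of operator norm less than one, so the base is contractible.
\end{proof}

Since $v_+$ has no zero, there is a holomorphic map
\begin{equation}\label{e4}
\Phi\,:\,\PP^n\times\PP^1\,\longrightarrow\,\FF\, ,\qquad
(y,\,\zeta)\,\longmapsto\,\big(\C\cdot(v_+,\,v_-),\ (\C\cdot v_+)\oplus\C^p\big)\, .
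\end{equation}
The second member of this flag always has signature $(1,\,p)$. Hence $\Phi^{-1}(D)\,=\,\{h\,>\,0\}$.
Writing $\Phi_y\,=\,\Phi(y,\,\cdot)$, we obtain from Proposition \ref{prop1} that
\begin{equation}\label{e5}
\Phi_y(\PP^1)\,\subset\,D\quad\Longleftrightarrow\quad y\,\notin\,K\, .
\end{equation}

By Lemma \ref{lem2} there is a $G$--invariant Hermitian metric on $D$, and it is complete. Let
$\omega_D$ be its fundamental form.

\begin{lemma}\label{lem3}
The continuous function
$$
\PP^n\setminus K\,\longrightarrow\,[0,\,\infty)\, ,\qquad
y\,\longmapsto\,\int_{\PP^1}\Phi_y^*\,\omega_D
$$
is proper.
\end{lemma}

\begin{proof}
By Lelong's lower bound for the area of an analytic set in a ball, and the homogeneity of $D$, there is
an $\varepsilon\,>\,0$ with the following property: a compact curve in $D$ has area at least
$\varepsilon$ in the ball of radius one around any of its points. Therefore connected compact curves
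of bounded area have bounded diameter.

Let $y_\nu\,\in\,\PP^n\setminus K$ be a sequence on which the function is bounded, and which converges
to $y\,\in\,\PP^n$. The sets $\Phi_{y_\nu}(\PP^1)$ have bounded diameter, and all of them meet the compact
subset $\Phi(\PP^n\times\{\infty\})$ of $D$. By completeness, they lie in one compact subset of $D$. That
subset is closed in $\FF$, so it contains $\Phi_y(\PP^1)$. Now \eqref{e5} gives $y\,\notin\,K$.
\end{proof}

\subsection{A simply connected ambient manifold}

A torsionfree cocompact lattice $\Gamma\,\subset\,G$ acts freely and properly on $D$, so
$M\,=\,\Gamma\backslash D$ is a compact complex manifold. The manifold $N$ in the next proposition
serves only to make our examples simply connected; for all other purposes $M$ can be used in its place.

\begin{proposition}\label{prop2}
There are a torsionfree cocompact lattice $\Gamma\,\subset\,G$, an open ball $\BB$ centered at the origin of
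a complex vector space, and a simply connected compact complex manifold $N$, such that $M\times\BB$ is
biholomorphic to an open subset of $N$.
\end{proposition}

\begin{proof}
Rescaling $x_-$ identifies $G$ with the special unitary group of $|x_+|^2-\sqrt{2}\,|x_-|^2$. Let
$\Gamma_0$ be the subgroup of matrices whose entries are algebraic integers of
${\mathbb Q}(\sqrt{2},\,\sqrt{-1})$. The Galois conjugate form $|x_+|^2+\sqrt{2}\,|x_-|^2$ is definite, so
$\Gamma_0$ is a cocompact lattice in $G$ \cite{BH}. It contains the noncentral involution
$$
\theta\,=\,{\rm diag}(-1,\,-1,\,1,\,\cdots,\,1)\, .
$$
Let $\Gamma_1$ be the subgroup generated by the $\Gamma_0$--conjugates of $\theta$. By a theorem of
Margulis, a normal subgroup of a lattice in a connected simple Lie group with finite center and real rank
at least two is central or of finite index \cite[Ch.~IV]{Ma}. The real rank of $G$ is $p\,\geq\,2$. Hence
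$\Gamma_1$ is a cocompact lattice. By Selberg's lemma it has a torsionfree normal subgroup $\Gamma$ of
finite index.

Choose a faithful projective linear action of the finite group $\Pi\,=\,\Gamma_1/\Gamma$ on some $\PP^b$,
and consider the normal compact complex space
$$
N_0\,=\,\Gamma_1\backslash(D\times\PP^b)\,=\,\Pi\backslash(M\times\PP^b)\, .
$$
The involution $\theta$ fixes the flag $(\C e_1,\,\C e_1\oplus\C^p)\,\in\,D$, and every projective linear
map has a fixed point. So $\Gamma_1$ is generated by elements which have a fixed point in the simply
connected manifold $D\times\PP^b$. For a properly discontinuous action on a simply connected manifold,
the fundamental group of the orbit space is the quotient of the group by the subgroup generated by such
elements \cite{Ar}. Therefore $N_0$ is simply connected.

Let $N\,\longrightarrow\,N_0$ be a resolution of singularities which is an isomorphism over the smooth
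locus. Resolving a normal complex space with quotient singularities does not change its fundamental
group \cite[Theorem 7.8]{Ko}. So $N$ is simply connected. Finally, let $\BB\,\subset\,\PP^b$ be a coordinate
ball whose translates under $\Pi$ are pairwise disjoint. Then $M\times\BB$ is an open subset of the smooth
locus of $N_0$, and hence of $N$.
\end{proof}

We fix these data, and we identify $M$ with the closed submanifold $M\times\{0\}$ of $N$. Let
$q\,:\,D\,\longrightarrow\,M$ be the covering map. We have the holomorphic map
\begin{equation}\label{e6}
\varphi\,=\,q\circ\Phi\,:\,\{h\,>\,0\}\,\longrightarrow\,M\,\subset\,N\, .
\end{equation}
Its domain contains both $(\PP^n\setminus K)\times\PP^1$ and $\PP^n\times\{|\zeta|\,\geq\,\rho\}$.

\section{Components of the Douady space and of the Barlet space}\label{se4}

\subsection{The manifold and the family of curves}

Let $Y\,\subset\,\PP^n$ be a closed subscheme, and $U\,\subset\,Y$ an open semialgebraic subset. We apply
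the constructions of Section \ref{se3} to the closed semialgebraic set $K\,=\,Y\setminus U$.

Choose homogeneous polynomials $F_1,\,\cdots,\,F_m$ of a common degree $e$ which define the scheme $Y$.
Let
$$
\tau\,:\,W\,\longrightarrow\,\PP^n
$$
be the projective bundle which compactifies the total space of $\OO_{\PP^n}(e)^{\oplus m}$. Denote by $\alpha$
the zero section, and by $\beta$ the section $(F_1,\,\cdots,\,F_m)$. For any complex space $S$, a holomorphic
map $\eta\,:\,S\,\longrightarrow\,\PP^n$ factors through $Y$ if and only if
$\alpha\circ\eta\,=\,\beta\circ\eta$.

Fix a projective embedding of $\FF$. The degree $\delta$ of the line bundle $\Phi_y^*\OO(1)$ does not
depend on $y\,\in\,\PP^n$. Put $k\,=\,2\delta+1$, and choose distinct complex numbers
$\lambda_0,\,\cdots,\,\lambda_k$ of absolute value greater than $\rho$. Inside
$$
P\,=\,\PP^1\times W\times N
$$
consider the subsets
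\begin{align*}
Z_0\,&=\,\{(\lambda_0,\,\beta(y),\,\varphi(y,\,\lambda_0))\,\mid\,y\,\in\,\PP^n\}\, ,\\
Z_j\,&=\,\{(\lambda_j,\,\alpha(y),\,\varphi(y,\,\lambda_j))\,\mid\,y\,\in\,\PP^n\}\, ,\qquad
1\,\leq\,j\,\leq\,k\, .
\end{align*}
They are pairwise disjoint closed submanifolds, each isomorphic to $\PP^n$.

\begin{definition}\label{def1}
Let $\pi\,:\,X\,\longrightarrow\,P$ be the blow-up of $P$ along $Z_0\cup\cdots\cup Z_k$.
\end{definition}

The three factors of $P$ are simply connected, and blowing up a submanifold preserves the fundamental
group. So $X$ is a simply connected compact complex manifold.

Consider the holomorphic map
$$
\psi\,:\,\PP^1\times U\,\longrightarrow\,P\, ,\qquad
(\zeta,\,y)\,\longmapsto\,(\zeta,\,\alpha(y),\,\varphi(y,\,\zeta))\, .
$$
The function $\zeta-\lambda_j$ vanishes on $Z_j$. Also, the restriction of $\psi$ to
$\{\lambda_j\}\times U$ factors through $Z_j$; for $j\,=\,0$ this holds because $\alpha$ and $\beta$ agree
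on $Y$. Consequently
\begin{equation}\label{e7}
\psi^{-1}(Z_j)\,=\,\{\lambda_j\}\times U
\end{equation}
as complex subspaces. These are Cartier divisors. By the universal property of the blow-up, $\psi$ has a
unique lift
$$
\widetilde\psi\,:\,\PP^1\times U\,\longrightarrow\,X\, .
$$
It is a family of sections of the projection $X\,\longrightarrow\,\PP^1$. Therefore
$(\widetilde\psi,\,{\rm pr}_U)$ embeds $\PP^1\times U$ in $X\times U$ as a closed subspace which is flat and
proper over $U$. Its fibers are smooth rational curves $C_y\,\subset\,X$. Let
\begin{equation}\label{e8}
\iota\,:\,U\,\longrightarrow\,{\mathcal D}(X)\, ,\qquad y\,\longmapsto\,[C_y]
\end{equation}
be the classifying map. It is injective, because the image of $C_y$ in $W$ is the point $\alpha(y)$.

\subsection{Deformations of the curves}

\begin{proposition}\label{prop3}
The map $\iota$ in \eqref{e8} is an open embedding of complex spaces.
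\end{proposition}

\begin{proof}
Fix a point $o\,\in\,U$. Let $S$ be an open neighborhood of $s_0\,=\,[C_o]$ in ${\mathcal D}(X)$, and
${\mathcal C}\,\subset\,X\times S$ the universal family. We shall shrink $S$ finitely many times, and
construct an inverse of $\iota$ on it.

The proper map ${\mathcal C}\,\longrightarrow\,\PP^1\times S$ is an isomorphism over $s_0$. After
shrinking $S$ it is finite, and then it is a closed embedding by Nakayama's lemma. Since $\mathcal C$ is
flat over $S$, the ideal of this embedding restricts to zero over $s_0$, so it vanishes after shrinking $S$
again. Thus $\mathcal C$ is given by a family of sections
$$
\sigma\,:\,\PP^1\times S\,\longrightarrow\,X\, .
$$

Let $W_0$ be a coordinate ball in $W$ around $\alpha(o)$. We may assume that $\pi\circ\sigma$ takes values in
the open subset $\PP^1\times W_0\times M\times\BB$ of $P$. Every holomorphic function on $\PP^1\times S$ is
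pulled back from $S$. Hence
$$
\pi\circ\sigma(\zeta,\,s)\,=\,(\zeta,\,w(s),\,g(\zeta,\,s),\,t(s))
$$
for holomorphic maps $w\,:\,S\,\longrightarrow\,W_0$, $g\,:\,\PP^1\times S\,\longrightarrow\,M$ and
$t\,:\,S\,\longrightarrow\,\BB$. Here and below, a formula involving $s$ denotes an identity of morphisms of
complex spaces.

We claim that, after shrinking $S$, the restriction of $\pi\circ\sigma$ to $\{\lambda_j\}\times S$ factors
through $Z_j$. The ideal of $Z_j$ becomes locally principal on $X$. So its inverse image under
$\pi\circ\sigma$ is generated near $(\lambda_j,\,s_0)$ by one function $u$. This ideal contains
$\zeta-\lambda_j$, so
$$
\zeta-\lambda_j\,=\,u\,u'
$$
for some germ $u'$. By \eqref{e7}, the restriction of $u$ to $\PP^1\times\{s_0\}$ has a simple zero at
$\lambda_j$. Therefore $u'$ is a unit, and the ideal is generated by $\zeta-\lambda_j$. This proves the claim.

Put $\eta\,=\,\tau\circ w\,:\,S\,\longrightarrow\,\PP^n$. By the claim and the definition of the $Z_j$,
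\begin{equation}\label{e9}
t\,=\,0\, ,\qquad \alpha\circ\eta\,=\,w\,=\,\beta\circ\eta\, ,\qquad
g(\lambda_j,\,s)\,=\,\varphi(\eta(s),\,\lambda_j)\quad(0\,\leq\,j\,\leq\,k)\, .
\end{equation}
In particular, $\eta$ factors through $Y$. As $\eta(s_0)\,=\,o$, we may assume that it factors through $U$.

Complex spaces are locally contractible, so we may take $S$ to be connected and simply connected. Since $q$ is an unramified
covering, $g$ has a unique holomorphic lift
$$
\widetilde g\,:\,\PP^1\times S\,\longrightarrow\,D
$$
with $\widetilde g(\cdot,\,s_0)\,=\,\Phi_o$. By \eqref{e9}, the maps $\widetilde g(\lambda_j,\,s)$ and
$\Phi(\eta(s),\,\lambda_j)$ from $S$ to $D$ are lifts of the same map to $M$. They agree at $s_0$, so
\begin{equation}\label{e10}
\widetilde g(\lambda_j,\,s)\,=\,\Phi(\eta(s),\,\lambda_j)\, ,\qquad 0\,\leq\,j\,\leq\,k\, .
\end{equation}

Now compare the two maps $\widetilde g(\zeta,\,s)$ and $\Phi(\eta(s),\,\zeta)$ from $\PP^1\times S$ to $\FF$.
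Each of them pulls $\OO(1)$ back to a line bundle of degree $\delta$ on $\PP^1\times\{s_0\}$. Because
$H^1(\PP^1,\,\OO)\,=\,0$, both line bundles become isomorphic to the pullback of $\OO_{\PP^1}(\delta)$ after
shrinking $S$. So, in homogeneous coordinates, the two maps are given by tuples $(a_i)$ and $(b_i)$ of
polynomials in $\zeta$ of degree at most $\delta$, with coefficients in $\OO(S)$. By \eqref{e10}, each
polynomial
$$
a_ib_l-a_lb_i\,\in\,\OO(S)[\zeta]
$$
vanishes at $\lambda_1,\,\cdots,\,\lambda_{2\delta+1}$. Its degree is at most $2\delta$, and the Vandermonde
matrix of these numbers is invertible over $\C$. Hence the polynomial is zero, and the two maps coincide.

Combining this with \eqref{e9} we get $\pi\circ\sigma\,=\,\psi\circ({\rm Id}\times\eta)$. By \eqref{e7}, the
inverse image of $Z_j$ under this map is the Cartier divisor $\{\lambda_j\}\times S$. So the map has only one
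lift to $X$, and
$$
\sigma\,=\,\widetilde\psi\circ({\rm Id}\times\eta)\, .
$$
This means that $\iota\circ\eta$ is the inclusion of $S$ in ${\mathcal D}(X)$. Conversely, over
$\iota^{-1}(S)$ the pullback of $\sigma$ is $\widetilde\psi$. Hence $w\circ\iota\,=\,\alpha$ there, and
$\eta\circ\iota$ is the identity map. Thus $\iota$ is a local isomorphism at $o$. Being injective, it is an
open embedding.
\end{proof}

\subsection{Limits of the curves}

The following fact is standard (compare \cite{Fu}).

\begin{lemma}\label{lem4}
Fix a Hermitian metric on $X$. Let $S$ be a complex space, and $T\,\subset\,X\times S$ a closed analytic subset
whose fiber $T_{s_0}$ has dimension at most one. Then the areas of the reduced fibers $T_s$ are bounded for $s$
near $s_0$.
\end{lemma}

\begin{proof}
Take $x\,\in\,T_{s_0}$. After a generic linear change, local coordinates $(x_i)$ centered at $x$ have the
property that $x$ is isolated in $T_{s_0}\cap\{x_i\,=\,0\}$ for every $i$. Then each map
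$(x_i,\,s)\,:\,T\,\longrightarrow\,\C\times S$ is finite near $(x,\,s_0)$, so its fibers there have bounded
cardinality. Hence the integrals of $\sqrt{-1}\,dx_i\wedge d\overline{x_i}$ over the part of $T_s$ in a small
neighborhood of $x$ are bounded for $s$ near $s_0$. Finitely many such neighborhoods cover $T_{s_0}$. As $X$ is
compact, they also cover the nearby fibers.
\end{proof}

\begin{theorem}\label{thm1}
Let $Y$ be a complex projective scheme, and $U\,\subset\,Y$ an open semialgebraic subset. Let $X$ be the simply
connected compact complex manifold of Definition \ref{def1}. The family of smooth rational curves $C_y$ identifies
\begin{enumerate}
\item $U$ with an open and closed subspace of ${\mathcal D}(X)$, and

\item $U_{\rm red}$ with an open and closed subspace of ${\mathcal B}(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop3}, the map $U\,\longrightarrow\,{\mathcal D}(X)$ is an open embedding. The natural map
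from the reduced Douady space to the Barlet space is a local isomorphism at every point which represents a
compact submanifold \cite[Ch.~V, \S~3]{Ba}. So the injective map
$U_{\rm red}\,\longrightarrow\,{\mathcal B}(X)$ is an open embedding as well.

It remains to prove that both images are closed. Suppose that $[C_{y_\nu}]$ converges to a point $\xi$, either in
${\mathcal D}(X)$ or in ${\mathcal B}(X)$. The support of $\xi$ has dimension one; in the first case this follows
from flatness. Lemma \ref{lem4}, applied to the support of the universal family, shows that the areas of the
curves $C_{y_\nu}$ are bounded.

The projection $X\,\longrightarrow\,N$ has bounded derivative, and on $C_y\,\cong\,\PP^1$ it is the map
$q\circ\Phi_y$ to $M$. Any two Hermitian metrics on the compact manifold $M$ are comparable. Therefore there is a
constant $\gamma$, independent of $y\,\in\,U$, such that
$$
\int_{\PP^1}\Phi_y^*\,\omega_D\,\leq\,\gamma\cdot{\rm area}(C_y)\, .
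$$
By Lemma \ref{lem3}, a subsequence of $y_\nu$ converges to a point $y\,\in\,\PP^n\setminus K$. As $Y$ is closed,
$y\,\in\,Y\setminus K\,=\,U$. Both ${\mathcal D}(X)$ and ${\mathcal B}(X)$ are Hausdorff, so $\xi\,=\,[C_y]$.
\end{proof}

Theorem \ref{thm1} applies, for example, to every quasi-projective scheme, to every domain in $\C^n$ defined by
finitely many strict real polynomial inequalities, and to the complement of a closed ball in $\PP^n$.

\begin{corollary}\label{cor1}
There is a simply connected compact complex manifold $X$ such that ${\mathcal D}(X)$ and ${\mathcal B}(X)$ have a
connected component which consists of smooth rational curves and is biholomorphic to
$$
\Sigma\,=\,\{x\,\in\,\C^2\,\mid\,1\,<\,|x|\,<\,2\}\, .
$$
This component has no plurisubharmonic exhaustion function, it is not holomorphically convex, and it is not a
Zariski open subset of a compact complex space.
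\end{corollary}

\begin{proof}
Apply Theorem \ref{thm1} to $\Sigma\,\subset\,\PP^2$. For $0\,<\,\varepsilon\,\leq\,1/2$, the closed disc
$\{x_1\,=\,1+\varepsilon,\ |x_2|\,\leq\,1\}$ lies in $\Sigma$. The boundaries of these discs lie in one compact
subset of $\Sigma$, while their centers leave every compact subset as $\varepsilon\,\to\,0$. The first two
assertions now follow from the maximum principle.

If $\Sigma$ were Zariski open in a compact complex space, the bounded function $x_1$ would extend
holomorphically to the normalization of the closure of $\Sigma$. It would then be constant, which it is not.
\end{proof}

\begin{remark}
The blow-up is needed to prescribe the component exactly, but pseudoconvexity already fails without it. Take
$K\,=\,\PP^2\setminus\Sigma$, and consider the locally homogeneous manifold $\PP^1\times M$. The graphs of the
maps $q\circ\Phi_y$ define a holomorphic map $\Sigma\,\longrightarrow\,{\mathcal B}(\PP^1\times M)$, which is proper
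by Lemma \ref{lem3} and the continuity of the area. A plurisubharmonic exhaustion function of the connected
component containing its image would pull back to one on $\Sigma$. So that component is not pseudoconvex.
\end{remark}

A compact complex surface carries a Gauduchon form, so the components of its space of curves are compact. The
dimension of the manifold in Corollary \ref{cor1} is much larger than three, and our method leaves the following
open.

\begin{question}\label{q1}
Is every connected component of ${\mathcal B}(X)$ pseudoconvex when $X$ is a compact complex threefold?
\end{question}

\section{The Hartogs extension problem}\label{se5}

We return to the question of Ivashkovich stated in Section \ref{se1}.

\begin{theorem}\label{thm2}
Let $U\,\subset\,\Delta^n$ be an open semialgebraic subset, and let $0\,<\,r\,<\,1$. There are a simply connected
compact complex manifold $N$ and a holomorphic map $f\,:\,\Delta^n\times A_r\,\longrightarrow\,N$ such that
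\begin{enumerate}
\item $f$ extends holomorphically to $U\times\Delta$, and

\item for $y\,\in\,\Delta^n\setminus U$, the map $f(y,\,\cdot)$ has no holomorphic extension to $\Delta$.
\end{enumerate}
Consequently, $U$ is the maximal open subset $V\,\subset\,\Delta^n$ such that $f$ extends meromorphically to
$V\times\Delta$.
\end{theorem}

\begin{proof}
Apply the constructions of Section \ref{se3} to $K\,=\,\PP^n\setminus U$. Rescaling the coordinate $\zeta$, we may
assume that $\rho\,=\,r$. Let $f$ be the restriction to $\Delta^n\times A_r$ of the map $\varphi$ in \eqref{e6}.
Statement (1) holds because $\varphi$ is defined on $U\times\PP^1$.

Take $y\,\in\,\Delta^n$, and suppose that a holomorphic map $g\,:\,\Delta\,\longrightarrow\,N$ extends
$f(y,\,\cdot)$. The analytic subset $g^{-1}(M)$ of $\Delta$ contains $A_r$, so $g$ takes values in $M$. Choose a
lift $\widetilde g\,:\,\Delta\,\longrightarrow\,D$ which agrees with $\Phi_y$ at one point of $A_r$. By the
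uniqueness of lifts, $\widetilde g\,=\,\Phi_y$ on $A_r$. By the identity theorem for maps to $\FF$, the equality
holds on $\Delta$. Thus $\Phi_y(\Delta)\,\subset\,D$. Since $\Phi_y$ also maps $\{|\zeta|\,\geq\,r\}$ into $D$, we
conclude from \eqref{e5} that $y\,\in\,U$. This proves (2).

Finally, suppose that $f$ extends meromorphically to $V\times\Delta$, and take $y\,\in\,V$. The extension is
holomorphic along $\{y\}\times A_r$, so the disc $\{y\}\times\Delta$ is not contained in its indeterminacy locus.
The restriction to this disc is therefore a meromorphic map, and it is holomorphic because the disc is a smooth
curve. By (2) we have $y\,\in\,U$.
\end{proof}

\end{document}
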